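\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\hG}{\widehat G}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\bar\omega}
\newcommand{\sm}{\setminus}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{Aomoto polylogarithms and the Grassmannian Lie coalgebra in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\bigskip
{\bf Summary}. For every $n$ we write the canonical real period of the Aomoto
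$n$-logarithm of any admissible pair of simplices as an explicit sum of
Grassmannian $n$-logarithms. The formula respects the scissors congruence
relations and the coproduct. Goncharov constructed a map of this kind for $n=3$
and conjectured that one exists for all $n$. We also define a cross-ratio of
$2n$ arbitrary points of $\PP^{n-1}$. It splits off the Goncharov Lie coalgebra
as a direct summand of the group of configurations. For a number field this
gives a Grassmannian presentation of the motivic Lie coalgebra.

\section{Introduction}

The Aomoto $n$-logarithm [A] is attached to two simplices $L,M$ in $\C\PP^n$. It
is the integral, over a chain bounded by $M$, of the $n$-form with logarithmic
poles on $L$. The Grassmannian $n$-logarithm is attached to $2n$ hyperplanes in
$\C\PP^{n-1}$. Up to a constant factor [GZ, Proposition 6.2] it equals
\begin{equation}\label{LG}
\cL^G_n(h_0,\dots,h_{2n-1})=\int_{\C\PP^{n-1}}\log|f_1|\,
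d\log|f_2|\wedge\dots\wedge d\log|f_{2n-1}|,\qquad (f_i)=h_i-h_0 .
\end{equation}

Goncharov [G1] found a map $a_3$ from generic pairs of tetrahedra to
configurations of six points in the plane. He proved that, followed by his
generalized cross-ratio, it respects the scissors congruence relations and the
coproduct, and computes the Aomoto trilogarithm modulo products (Theorems 3.2,
3.3 and 3.9 there). He conjectured that configurations of $2n$ points in
$\PP^{n-1}$, modulo explicit relations, form the motivic Lie coalgebra
(Conjecture 4.2), and that a map $a_n$ exists in each weight (Conjecture 4.3).
We construct the cross-ratio, the Lie coalgebra and the map $a_n$ for all $n$.

\medskip
{\bf 1. The groups}. Let $F$ be an infinite field and $n\ge2$. We regard
hyperplanes as points of the dual space, represent points by vectors, and write
$\Delta$ for the determinant. A tuple of nonzero vectors in an $n$-dimensional
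space is {\it unstable} if $2k$ of them lie in a $k$-dimensional subspace for
some $0<k<n$. Otherwise it is {\it stable}. Let $\hG_n(F)$ be the $\Q$-vector
space generated by all $2n$-tuples of points of $\PP^{n-1}(F)$, with the
following relations.

1) Projective invariance and skew-symmetry.

2) Unstable tuples are zero.

3) $\sum(-1)^i(x_0,\dots,\hat x_i,\dots,x_{2n})=0$ for any points of $\PP^{n-1}$.

4) $\sum(-1)^i(x_i|x_0,\dots,\hat x_i,\dots,x_{2n})=0$ for distinct points of
$\PP^n$, no $2n$ of which lie in a hyperplane. The bar denotes projection from
$x_i$.

These are the functional equations of $\cL_n^G$ from [G1, Theorem 4.1]. On the
need for a hypothesis in 4), see [PW, Remark 7.2].

Let $\cG_\bullet(F)$ be the Goncharov Lie coalgebra of Kupers, Rudenko and
Sierra [KRS1], with cobracket $\delta$. It is spanned by correlators
$\Cor(x_0,\dots,x_n)$, $x_i\in F$; see s.~2.3. Let $A_n(F)$ be the scissors
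congruence group of admissible pairs of simplices, and $\nu$ the coproduct of
generic pairs; see s.~5.1.

\medskip
{\bf 2. Three formulas}. Let $T$ be a plane trivalent tree with leaves
$0,\dots,n$ in cyclic order. Put $x_i$ at the leaf $i$ and a variable at each
internal vertex. Equating the values at the two ends of an edge defines a
hyperplane in $\mathbb A^{n-1}$. Root $T$ at $0$ and order its edges
recursively: the root edge, then the branch with the smaller leaves, then the
other branch. Let $X_T(x)$ be the hyperplane at infinity followed by these
$2n-1$ hyperplanes. Set
\begin{equation}\label{tn}
t_n(x_0,\dots,x_n)=\sum_T X_T(x).
\end{equation}

For a stable configuration set
\begin{equation}\label{rn}
r_n(u,v,x_1,\dots,x_{2n-2})=(-1)^{\frac{n(n+1)}2}\frac{(n-1)!^2}{(2n)!}
\Alt_{2n}\Cor(0,\rho_1,\dots,\rho_n),
\end{equation}
$$
\rho_k=\frac{\Delta(x_k,\dots,x_{k+n-2},u)}{\Delta(x_k,\dots,x_{k+n-2},v)} .
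$$
Here $\Alt$ is the signed sum over permutations, and terms with a zero
denominator are omitted. On unstable configurations set $r_n=0$.

For an admissible pair $(L;M)=(l_0,\dots,l_n;m_0,\dots,m_n)$ of bases of
$F^{n+1}$, choose generic vectors $u,v$ and set
\begin{equation}\label{an}
a_n(L;M)=-\Alt_L\Alt_M\,t_n(\rho_0,\dots,\rho_n),\qquad
\rho_k=\frac{\Delta(l_{k+1},\dots,l_n,m_0,\dots,m_{k-1},u)}
{\Delta(l_{k+1},\dots,l_n,m_0,\dots,m_{k-1},v)} .
\end{equation}
Here we keep only the orderings for which all
$\Delta(l_k,\dots,l_n,m_0,\dots,m_{k-1})$ are nonzero.

\medskip
{\bf 3. The results}. For a generic pair over $\C$, let $\cL_n(L;M)$ be the
canonical real period [G4] of the framed Hodge--Tate structure
$H^n(\C\PP^n\sm L,M)$.

\begin{theorem}\label{A}
Formulas (\ref{tn}) and (\ref{rn}) define homomorphisms
$t_n:\cG_n(F)\to\hG_n(F)$ and $r_n:\hG_n(F)\to\cG_n(F)$, and
$r_nt_n={\rm id}$.
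\end{theorem}

\begin{theorem}\label{B}
a) Formula (\ref{an}) defines a homomorphism $a_n:A_n(F)\to\hG_n(F)$ which does
not depend on $u,v$.

b) Put $\bar a_n=r_na_n$, and let $\bar a_1$ be the cross-ratio. Then
$\delta\bar a_n=(\bar a\wedge\bar a)\nu$ on generic pairs.

c) The function $\cL_n$ extends continuously to all admissible pairs of
nondegenerate simplices in $\C\PP^n$. For all of them
$$\cL_n(L;M)=c_n\,\cL_n^G(a_n(L;M)),$$
where $c_n\neq0$ depends only on $n$.
\end{theorem}

Define $G_n(F)$ by adding to 1)--4) the relations $X=t_nr_n(X)$, and put
$G_1(F)=F^*\otimes\Q$. As in weight three, the extra relation expresses a
configuration through degenerate ones. Sorting configurations by their vanishing
minors, we get finitely many families of relations, defined over $\mathbb Z$.

\begin{corollary}
The maps $r_n$ identify $G_\bullet(F)$ with the Lie coalgebra $\cG_\bullet(F)$.
Its components of weights $2$ and $3$ are $B_2(F)_\Q$ and $B_3(F)_\Q$. If $F$ is
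a number field, its finite-dimensional graded comodules form the category of
mixed Tate motives over $F$.
\end{corollary}

The first assertion is immediate from Theorem \ref{A}. The others then follow
from [KRS1, Theorem C.c] and the main theorem of [KRS2].

We thus obtain Conjectures 4.2a) and 4.3 of [G1] in all weights, and Conjecture
4.2b) for number fields, with the following understanding. First, [G1] defines
$\nu$ only for generic pairs, so b) concerns those. Second, [G1] does not
normalize the real period. We use the canonical one, and at nongeneric pairs we
take its limit (compare [G2, \S4]). Other normalizations differ by polynomials
in periods of lower weight, and we claim no linear formula for them. Third, [G1]
expects $\cL_n^G$ to descend to $G_n(\C)$. By [GZ] this already fails for
$G_3=B_3\otimes\Q$. We show instead that $\cL_n^G$ is a multiple of the real
period on the summand $t_n(\cG_n)$, which maps isomorphically to $G_n$. We do
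not prove Conjecture 4.2b) for general fields, nor Conjecture 4.4 on the kernel
of $\bar a_n$.

\medskip
{\bf 4. Earlier work}. Weight two is due to [BGSV], and Zhao [Z] treated
nongeneric pairs in weight three. Weight four is studied in [G1, \S5] and [GR].
The closest result in all weights is that of Charlton, Gangl and Radchenko
[CGR]. For generic configurations, and on the level of symbols, they express
the Aomoto polylogarithm and the multivalued Grassmannian polylogarithm of [G3]
by iterated integrals. The ratios $\rho_k$ in (\ref{rn}) and (\ref{an}) are
modelled on theirs. Formula (\ref{tn}) is read off from Goncharov's integral for
Hodge correlators [G4]. The symbol and the cocycle of Section 2 come from [CRR]
and [KRS1]. What we add is the passage from correlators back to configurations
modulo 1)--4), the splitting, and exact identities over $F$ which hold for
degenerate configurations as well.

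Section 3 constructs $r_n$, Section 4 completes the proof of Theorem \ref{A},
and Section 5 proves Theorem \ref{B}.

\section{Steinberg modules and correlators}

Let $V$ be a vector space of dimension $n\geq1$. For tuples put
$d(x_1,\dots,x_m)=\sum(-1)^{i-1}(x_1,\dots,\hat x_i,\dots,x_m)$. If a tuple is
split into subtuples $A,B$, then $\eps(A,B)$ is the sign of the resulting
permutation.

\medskip
{\bf 1. The double Steinberg module}. The Orlik--Solomon algebra $\Omega(V)$
over $\Q$ has odd generators $\omega_x$, $x\in\PP(V)$, and relations
$\partial(\omega_{x_0}\cdots\omega_{x_k})=0$ for dependent $x_i$, where
$\partial$ is the odd derivation with $\partial\omega_x=1$ [OS]. Monomials in
dependent vectors vanish. The top degree is the Steinberg module $\St(V)$,
spanned by $[A]=\omega_A=\omega_{a_1}\cdots\omega_{a_n}$. Sending $[A]$ to the
alternating sum of its coordinate flags embeds $\St(V)$ in the space spanned by
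complete flags. Hence passing to dual bases defines an isomorphism
$\St(V)\cong\St(V^*)$.

For $n+1$ nonzero vectors $X$ we have the additivity relation $[dX]=0$. Dually,
let $P=(l_0,\dots,l_n)$ be a basis of a space $E$, and let $V\subset E$ be a
hyperplane not spanned by members of $P$. Identify $E/l_i$ with $V$ when
$l_i\notin V$. Then
\begin{equation}\label{dual}
\sum_{l_i\notin V}(-1)^i[P\sm l_i]=0\quad\mbox{in }\St(V).
\end{equation}
This is additivity for the restriction to $V$ of the basis dual to $P$.

In the graded tensor square of $\Omega(V)$ denote the generators of the second
factor by $\bo_x$. The top degree is $\St^2(V)=\St(V)\otimes\St(V)$, where
$[A]\otimes[B]=\omega_A\bo_B$. Put $\xi_x=\omega_x+\bo_x$ and
$\xi_Y=\prod_{x\in Y}\xi_x$. One may think of $\xi_x$ as $d\log|x|^2$.

\begin{lemma}\label{s}
a) If $S$ consists of $2k$ vectors in a $k$-dimensional subspace, $k>0$, then
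$\xi_S=0$.

b) If $|Y|=2n-1$, then $s(Y):=\omega_v\xi_Y\in\St^2(V)$ does not depend on
$v\neq0$.

c) If $|X|=2n$, then $s(dX)=0$.
\end{lemma}

{\bf Proof}. The derivation $D=\partial-\bar\partial$ kills all $\xi_x$. If $y$
has top degree, applying $D$ to $\omega_wy=0$ gives $y=\omega_wDy$. Use this for
$y=\xi_S$, in the algebra of the subspace, to get a), and for $y=\omega_v\xi_Y$
to get b). Finally $s(dX)=\omega_v\partial\xi_X=0$ by a). \qed

{\bf 2. Words}. We consider linear combinations of words $[p_1|\dots|p_n]$ with
letters in $\PP(V^*)$. Such a combination, with coefficients $c$, is
{\it integrable} if
\begin{equation}\label{int}
\sum_{p\ne q\in\ell}c(\dots,p,q,\dots)\,(\{p\}-\{q\})=0
\end{equation}
for each pair of adjacent places, each line $\ell$, and each choice of the
remaining letters.

Let $(x_1,\dots,x_{2n})$ be a sequence in which every $n$ consecutive vectors
form a basis. Attach to it the word whose letter $p_k$ kills
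$x_{k+1},\dots,x_{k+n-1}$. Attach zero to all other sequences. The
{\it symbol} $\sigma([A]\otimes[B])$ is the alternation of the word of $(A,B)$
over the orderings of $A$ and of $B$.

Equivalently, take the flags $F_k=\langle a_{k+1},\dots,a_n\rangle^\perp$ and
$F'_k=\langle b_1,\dots,b_{n-k}\rangle^\perp$. The word is nonzero exactly when
they are opposite, and then the letters $p_k=F_k\cap F'_{n+1-k}$ form a basis.
So $\sigma$ is well defined on $\St^2(V)$. It is integrable. Indeed, fixing
$\ell$ and the letters other than $p_k,p_{k+1}$ leaves two choices for $F_k$ and
two for $F'_{n-k}$, and the four terms $\pm(\{p\}-\{q\})$ cancel.

If $V=U'\oplus U''$, with bases $A',B'$ of $U'$ and $A'',B''$ of $U''$, then
\begin{equation}\label{mult}
\sigma([A',A'']\otimes[B',B''])=\sigma([A']\otimes[B'])\cdot
\sigma([A'']\otimes[B'']),
\end{equation}
where the dot is the shuffle product. This holds because the vectors $x_k$ and
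$x_{k+n}$ must lie in the same summand.

A {\it common face} of two bases is a nonzero proper subspace spanned by a part
of each.

\begin{lemma}\label{lim}
Let a pair of bases $(A_t;B_t)$ tend to a pair of bases $(A;B)$, either over
$F(t)$ as $t\to0$ or along a sequence of generic pairs over $\C$. Suppose that
its symbol tends letter by letter to $z$. Then $z-\sigma([A]\otimes[B])$ is a
combination of words each of which spans the annihilator of a common face of
$A$ and $B$.
\end{lemma}

{\bf Proof}. Collinear points have collinear limits, so the cancellation of four
terms persists and $z$ is integrable. Let $z_N$ be the part of $z$ whose words
span $N\subset V^*$. All words in one equation (\ref{int}) have the same span,
so $z_N$ is integrable. The limit letters form a basis exactly when the limit
flags are opposite. Hence $z_{V^*}=\sigma([A]\otimes[B])$.

Suppose $z_N\ne0$. We claim that the first letters of its words span $N$. If
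not, they lie in a hyperplane $H$ of $N$. Choose a word of $z_N$ with
$p_{i+1}\notin H$ and $i$ as small as possible. Then $i\geq1$, and all words of
$z_N$ have their $i$-th letter in $H$. The line through $p_i,p_{i+1}$ meets $H$
only in $p_i$. So in (\ref{int}) only the chosen word contributes to
$\{p_{i+1}\}$, a contradiction. In the same way the last letters span $N$.

First letters belong to the basis dual to $A$, and last letters to the basis
dual to $B$. Thus $N^\perp$ is a common face or zero. \qed

{\bf 3. The cocycle}. Words modulo shuffle products form a Lie coalgebra with
$\delta[p_1|\dots|p_n]=\sum_{0<k<n}[p_1|\dots|p_k]\wedge[p_{k+1}|\dots|p_n]$.
This map is injective for $n\ge2$. For affinely independent $q_i\in V^*$, the
symbols of the Steinberg correlators are the elements determined by
$C(q_0,q_1)=[q_1-q_0]$ and
\begin{equation}\label{cob}
\delta C(q_0,\dots,q_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}
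C(q_j,\dots,q_{j+i})\wedge C(q_j,q_{j+i+1},\dots,q_{j+n}),
\end{equation}
with indices modulo $n+1$. For $u,v\in V\sm0$ define $\phi(z;v,u)$, linearly in
$z$, by
$$
\phi([p_1|\dots|p_n];v,u)=\Cor\Bigl(0,\frac{p_1(u)}{p_1(v)},\dots,
\frac{p_n(u)}{p_n(v)}\Bigr).
$$
A word with a letter killing $v$ contributes zero, and $\Cor(x,\dots,x)=0$ by
convention. We use the following two results.

(I) [CRR]; see also [KRS1, \S1.3.1]. {\it An integrable combination of words
which are bases of $V^*$ is congruent modulo shuffles to a combination of the
$C(q_0,\dots,q_n)$.}

(II) [KRS1, Theorem C]. {\it The space $\cG_n(F)$ is presented by the generators
$\Cor(x_0,\dots,x_n)$ and the following relations: invariance under translations
and cyclic permutations, the shuffle relations in $x_1,\dots,x_n$, and the
decomposition relations
\begin{equation}\label{dec}
\Cor(q_0(u),\dots,q_n(u))-\Cor(q_0(v),\dots,q_n(v))=\phi(C(q_0,\dots,q_n);v,u).
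\end{equation}
The cobracket of a correlator with distinct arguments has the form (\ref{cob}).
The map $x\mapsto\Cor(0,x)$ identifies $F^*\otimes\Q$ with $\cG_1(F)$.}

For $y\in\St^2(V)$ write $\phi(y;v,u)$ for $\phi(\sigma(y);v,u)$. It is
invariant under $GL(V)$. It depends only on $\sigma_v(y)$, the part of
$\sigma(y)$ in which no letter kills $v$. By (I) and (\ref{dec}),
\begin{equation}\label{coc}
\phi(y;v,u)+\phi(y;u,w)=\phi(y;v,w).
\end{equation}
For $n\ge2$ the shuffle relations give $\Cor(0,\lambda,\dots,\lambda)=0$. So
$\phi$ depends only on the lines through $u$ and $v$, and correlators are
invariant under dilations.

\medskip
{\bf 4. A vanishing lemma}. The next statement is an algebraic counterpart of
Kontsevich's vanishing lemma [K, \S6.6].

\begin{lemma}\label{van}
Let $U\subset V$ have codimension $l>0$. Let $y\in\St^2(U)$ and $u,v\in U\sm0$,
and let $Y$ consist of $2l$ nonzero vectors of $V$. Then $\phi(y\,\xi_Y;v,u)=0$.
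\end{lemma}

{\bf Proof}. We have $y\,\xi_Y=\sum\eps(A,B)\,y\,\omega_A\bo_B$, summed over the
splittings of $Y$ into two bases of $V/U$. We may assume that there is one. Put
$$
g(\kappa)=\sum_{x\in Y}\kappa_xx,\qquad K=\{\kappa\in F^Y:\ g(\kappa)\in U\}.
$$
Then $\dim K=l$. Our splittings are exactly those for which the coordinates
$(\kappa_a)_{a\in A}$ and $(\kappa_b)_{b\in B}$ are both bases of $K^*$. Let
$A',B'$ be the dual bases of $K$.

Define $j:K\to U\oplus K$ by $j(\kappa)=(-g(\kappa),\kappa)$. The isomorphism
$U\oplus K\to V$, $(x,\kappa)\mapsto x+\sum_{a\in A}\kappa_aa$, fixes $U$, sends
$A'$ to $A$, and sends $j(B')$ to $-B$. Therefore
$$
\phi(y\,\omega_A\bo_B;v,u)=\phi(y\,\omega_{A'}\bo_{j(B')};v,u).
$$
The right side is a linear function of $[A']\otimes[B']\in\St^2(K)$, and this
function is the same for all splittings. Under $\St^2(K)\cong\St^2(K^*)$ the sum
$\sum\eps(A,B)[A']\otimes[B']$ becomes $\prod_{x\in Y}\xi_{\kappa_x}$. It is
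zero by Lemma \ref{s}a). \qed

\section{The cross-ratio of $2n$ points in $\PP^{n-1}$}

{\bf 1. An invariant definition}. Let $n\geq2$. For any $2n$ nonzero vectors
$X=(x_1,\dots,x_{2n})$ of $V$ put
$$
R(X)=\sum_i(-1)^{i-1}\phi(s(X\sm x_i);w,x_i).
$$
By (\ref{coc}) and Lemma \ref{s}c), this does not depend on $w\neq0$.

\begin{proposition}\label{R}
The map $R$ respects the relations 1), 2) and 3).
\end{proposition}

{\bf Proof}. Relation 1) is clear. For $|X|=2n+1$, the terms of $R(dX)$ with
last argument $x_i$ add up to $\pm\phi(s(d(X\sm x_i));w,x_i)=0$. This gives 3).

For 2), let $X=(S,Y)$, where $S$ consists of $2k$ vectors in a $k$-dimensional
subspace $U\neq V$. Take $w\in U$. If $x_i\in Y$, then $s(X\sm x_i)=0$ by Lemma
\ref{s}a). If $x_i\in S$, then $s(X\sm x_i)=s(S\sm x_i)\,\xi_Y$, and Lemma
\ref{van} applies. \qed

For $i\ne j$ put $R_{ij}(X)=(-1)^{i-1}\phi(s(X\sm x_i);x_j,x_i)$. Taking $w=x_j$
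gives
\begin{equation}\label{col}
R(X)=\sum_{i:\,i\ne j}R_{ij}(X)\quad\mbox{for each }j.
\end{equation}

\begin{lemma}\label{naive}
If $X$ is stable, then $R_{ij}(X)$ is the sum of the terms of
$\Alt_{2n}\Cor(0,\rho_1,\dots,\rho_n)$ in (\ref{rn}) in which the $i$-th vector
plays the role of $u$ and the $j$-th that of $v$.
\end{lemma}

{\bf Proof}. Let $X=(u,v,Y)$. Then
$s(v,Y)=\omega_v\bo_v\xi_Y=\sum\eps(A,B)[v,A]\otimes[B,v]$, summed over the
splittings of $Y$ into two bases of $V/v$. Only the sequences
$(v,x_1,\dots,x_{2n-2},v)$ contribute to $\sigma_v([v,A]\otimes[B,v])$. They do
so when
$$
D_k:=\Delta(x_k,\dots,x_{k+n-2},v)\ne0\ \ (k\le n),\qquad
\Delta(x_k,\dots,x_{k+n-1})\ne0\ \ (k<n).
$$
We must show that dropping the second condition does not change the sum of
words.

Replace each $a\in A$ by $a+t\lambda_av$, with generic $\lambda_a\in F$. The
$D_k$ do not change. The second determinant becomes an affine function of the
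$t\lambda_a$ in which $t\lambda_{x_k}$ has coefficient $\pm D_{k+1}$. So the
second condition now follows from the first. As $t\to0$, the deformed $\sigma_v$
tends to the sum without the second condition.

By Lemma \ref{lim}, the two sums differ by words attached to common faces not
containing $v$. Such a face, of dimension $k$, would contain $k$ vectors of $A$
and $k$ of $B$. Stability excludes this. \qed

Summing (\ref{col}) over $j$ we obtain, for all configurations,
\begin{equation}\label{norm}
r_n=(-1)^{\frac{n(n+1)}2}\frac{(n-1)!^2}{(2n-1)!}\,R .
\end{equation}

{\bf 2. Duality}. The Gale dual $X^\vee$ of a spanning tuple $X$ is the tuple of
coordinate functions on the space of linear relations of $X$. We use its
standard properties. It is an involution exchanging deletion and projection. The
rank of the complement $S^c$ in $X^\vee$ is $|S^c|+{\rm rk}\,S-\dim V$. Up to a
common factor, the maximal minors satisfy
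$\Delta^\vee(S^c)=\eps(S,S^c)\Delta(S)$.

By the rank formula, duality preserves stable $2n$-tuples. It takes each
relation 4) to a relation 3). Conversely, in a relation 3) either $2n-1$ points
lie in a hyperplane, and all terms are unstable, or the dual is a relation 4).
So duality is an involution of $\hG_n(F)$.

\begin{proposition}\label{gale}
If $X$ is stable, then $R(X^\vee)=(-1)^nR(X)$, and
\begin{equation}\label{row}
R(X)=\sum_{j:\,j\ne i}R_{ij}(X)\quad\mbox{for each }i.
\end{equation}
\end{proposition}

{\bf Proof}. Match the ordering $(u,v,x_1,\dots,x_{2n-2})$ of $X$ with the
ordering $(v,u,x_n,\dots,x_{2n-2},x_1,\dots,x_{n-1})$ of $X^\vee$. Their signs
differ by $(-1)^n$. The numerators of $\rho_k$ for the two orderings are
complementary minors, and so are the denominators. The two signs $\eps$ are
opposite, so $\rho_k^\vee=-\rho_k$. By Lemma \ref{naive},
$R_{ji}(X^\vee)=(-1)^nR_{ij}(X)$. Both assertions now follow from (\ref{col}).
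\qed

Since $R$ respects 3), it therefore respects 4). Thus $r_n$ is well defined on
$\hG_n(F)$.

\section{Trees and the Grassmannian Lie coalgebra}

{\bf 1. The dual of a tree configuration}. Let $q_0,\dots,q_n$ be an affine
basis of $V^*$. Let $e_1,\dots,e_n$ be the basis dual to the $q_i-q_0$, and put
$v=e_1+\dots+e_n=-e_0$. Then $(q_i-q_j)(e_k)=\delta_{ik}-\delta_{jk}$, so
permuting the $q_i$ permutes the $e_i$. To an edge of $T$ attach the vector
$e_I=\sum_{i\in I}e_i$, where $I$ is the set of leaves it separates from the
root. As a point of $\PP(V)$ it does not depend on the root. We get a
$(2n-1)$-tuple
$$Y_T=(v,Y_{T'},Y_{T''}),$$
where $T',T''$ are the two branches. For $n=1$ it is $(e_1)$. Put
$Z(q_0,\dots,q_n)=\sum_TY_T$. In this section tuples are taken modulo
skew-symmetry.

Let $u\ne0$ and $x_i=q_i(u)$. The relations of $(u,Y_T)$ have a basis consisting
of $u=\sum(x_i-x_0)e_i$ and one relation $e_I=e_{I'}+e_{I''}$ for each internal
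vertex. Reading off the coefficient of each vector in a general relation, we
find
\begin{equation}\label{tree}
(u,Y_T)^\vee=X_T(x),\qquad (u,Z(q))^\vee=t_n(x_0,\dots,x_n).
\end{equation}

\begin{lemma}\label{Z}
The element $Z(q_0,\dots,q_n)$ is cyclically invariant and satisfies the shuffle
relations in $q_1,\dots,q_n$. For $n\geq2$,
$$
dZ(q)=\sum_{j=0}^n\sum_{i=1}^{n-1}
\bigl(Z(q_j,\dots,q_{j+i}),\,Z(q_j,q_{j+i+1},\dots,q_{j+n})\bigr).
$$
\end{lemma}

{\bf Proof}. Up to an even permutation, $Y_T$ is the root edge followed by the
pairs of outgoing edges at all internal vertices. This description makes sense
for any initial edge. Passing to an adjacent initial edge permutes three edges
cyclically. This gives cyclic invariance.

Branches have an odd number of edges. So exchanging two branches changes the
sign of $Y_T$, just as it changes the sign of the Lie monomial $[T]$. Hence the
coefficient of $Y_T$ in $Z(q_0,q_{i_1},\dots,q_{i_n})$ is that of the word
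$i_1\dots i_n$ in $[T]$. Lie polynomials are orthogonal to shuffles, which gives
the shuffle relations.

An internal edge can be flipped. The two trees differ in subtuples
$(e,e',Y_1,Y_2,Y_3)$ and $(e,Y_1,e'',Y_2,Y_3)$, and the terms omitting $e'$ and
$e''$ cancel in $dZ$. Omitting the root edge gives the terms with $j=0$. By
cyclic invariance the other leaves give the remaining terms. \qed

{\bf 2. The decomposition relations}. Let $S(V)$ be the space spanned by
$(2n-1)$-tuples of points of $\PP(V)$, modulo skew-symmetry, unstable tuples and
all $dX$ with $|X|=2n$. We need two properties of it.

(i) The element $(u,Y)-(w,Y)\in\hG_n(F)$ depends only on the class of $Y$ in
$S(V)$. Indeed, $(u,dX)=X$ by relation 3).

(ii) Let $U\subset V$ be a nonzero subspace of codimension $l>0$, and let
$|Y'|=2l$. Then $Y\mapsto(Y,Y')$ induces a map $S(U)\to S(V)$. Indeed, if $X$
consists of $2\dim U$ vectors of $U$, then $(dX,Y')=d(X,Y')-(X,dY')$, and the
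last terms are unstable.

For $w\in V$ and a word which is a basis of $V^*$, put
$\tau_w[p_1|\dots|p_n]=Z(0,p_1,\dots,p_n)$, where the letters are scaled so that
$p_i(w)=1$. If some $p_i(w)=0$, put $\tau_w=0$ on this word. By Lemma \ref{Z},
$\tau_w$ kills shuffles.

\begin{lemma}\label{tau}
For every $w\ne0$ we have $Z(q)=\tau_wC(q)$ in $S(V)$.
\end{lemma}

{\bf Proof}. We use induction on $n$; the case $n=1$ is clear. A term
$z'\wedge z''$ of $\delta z$ determines a decomposition of $V^*$. Hence it
determines a decomposition $V=U'\oplus U''$, and $w=w'+w''$. The recursion for
$Y_T$ says that $\tau_wz=\sum(w,\tau_{w'}z',\tau_{w''}z'')$.

On the other hand $d(w,Z)=Z-(w,dZ)$. So in $S(V)$ we have
$Z(q)=\sum(w,Z',Z'')$ by Lemma \ref{Z}, with one term for each term
$C'\wedge C''$ of (\ref{cob}). If $w'$ or $w''$ is zero, then $(w,Z',Z'')$ is
unstable, and the matching term of $\tau_wC(q)$ is zero. Otherwise
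$(w,Z',Z'')=(w,\tau_{w'}C',\tau_{w''}C'')$ by induction and (ii). \qed

Every tuple in $\tau_wC(q)$ contains $w$. So (i) and Lemma \ref{tau} give
$$
(u,Z(q))-(w,Z(q))=(u,\tau_wC(q))\quad\mbox{in }\hG_n(F).
$$
By (\ref{tree}), the dual of this identity is the relation (\ref{dec}) for
$t_n$. Translation invariance is clear, and Lemma \ref{Z} gives the other
relations of (II). Thus $t_n$ is well defined on $\cG_n(F)$.

\medskip
{\bf 3. The composition $r_nt_n$}.

\begin{lemma}\label{one}
For $n\geq 2$ and any $u\ne0$ we have $R(u,Y_T)=(2n-1)\,\phi(s(Y_T);v,u)$.
\end{lemma}

{\bf Proof}. We first show that $\phi(s(Y_T);e,e')=0$ for all $e,e'\in Y_T$. By
(\ref{coc}) it suffices to treat two edges at a common vertex. The triple $S$ of
vectors at this vertex spans a plane, and $s(Y_T)=\pm s(S)\,\xi_{Y_T\sm S}$. For
$n>2$, Lemma \ref{van} applies. For $n=2$ the value is
$\pm(\Cor(0,0,1)-\Cor(0,1,0))=0$.

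So $\phi(s(Y_T);e,u)$ is the same for all $e\in Y_T$. If $(u,Y_T)$ is stable,
the lemma follows from (\ref{row}) with $i=1$. Otherwise the left side is zero.
Choose $2k$ vectors $S$ of $(u,Y_T)$ in a subspace of dimension $k<n$. If
$u\notin S$, then $s(Y_T)=0$. If $u\in S$, take $e\in S\sm u$; then
$\phi(s(Y_T);e,u)=0$ by Lemma \ref{van}. \qed

For nonempty words $z',z''$, take the sum of the shuffles which begin with the
first letter of $z'$ and end with the last letter of $z''$. Subtract the same
sum with $z',z''$ exchanged, and denote the result by $z'*z''$. Put
$p_i=q_i-q_0$. Let $z_T$ be the $*$-product of $p_1,\dots,p_n$, bracketed
according to $T$.

\begin{lemma}\label{two}
$\sigma_v(s(Y_T))=(-1)^{n(n-1)/2}z_T$.
\end{lemma}

{\bf Proof}. The case $n=1$ is clear. Let $Y_1,Y_2$ be the tuples of the two
branches. Let $U_i$ be their spans, $k_i=\dim U_i$, and let $v_i$ be their root
vectors, so that $v=v_1+v_2$. Put $\theta_i=\omega_v\omega_{v_i}$ and
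$\eta=\xi_{Y_1\sm v_1}\xi_{Y_2\sm v_2}$. Using
$\omega_{v_1}\omega_{v_2}=\theta_2-\theta_1$, we find
$$
s(Y_T)=(\theta_2\bar\theta_1-\theta_1\bar\theta_2)\eta,\qquad
s(Y_1)s(Y_2)=(\theta_2\bar\theta_1+\theta_1\bar\theta_2
-\theta_1\bar\theta_1-\theta_2\bar\theta_2)\eta .
$$
By (\ref{mult}), $\sigma_v$ of the second expression is
$(-1)^{k_1k_2}\sigma_{v_1}(s(Y_1))\cdot\sigma_{v_2}(s(Y_2))$.

The element $\theta_i\bar\theta_j\eta$ is a combination of terms
$[v,v_i,A_1,A_2]\otimes[v,v_j,B_1,B_2]$, where $(v_m,A_m)$ and $(v_m,B_m)$ are
bases of $U_m$. In each word of its $\sigma_v$ the first letter kills $U_i$ and
the last letter kills $U_j$. So the four summands sort the shuffles by the
origin of their first and last letters. Hence
$$\sigma_v(s(Y_T))=(-1)^{k_1k_2}\sigma_{v_1}(s(Y_1))*\sigma_{v_2}(s(Y_2)),$$
and we conclude by induction. \qed

\begin{lemma}\label{three}
$\sum_Tz_T\equiv\binom{2n-2}{n-1}[p_1|\dots|p_n]$ modulo shuffles.
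\end{lemma}

{\bf Proof}. The argument imitates the flatness of the twistor connection of
[G4]. For any word $z=[a_1|\dots|a_n]$ let $g(z)$ be the sum of all bracketings
of $a_1*\dots*a_n$. Consider the series
$$G=\sum_zg(z)\otimes X_{a_1}\cdots X_{a_n}$$
in noncommuting variables $X_a$, with coefficients in the shuffle algebra. Let
$N$ be the degree operator in the $X_a$. Let $\lambda_a$ remove the first letter
of a word if it is $a$, and kill the word otherwise. Let $\mu_b$ do the same
with the last letter. These operators are derivations. Put $P_a=\lambda_aG$,
$Q_b=\mu_bG$ and $H=(2N-1)G$. The definition of $*$ gives
$$\mu_bP_a=\lambda_aQ_b=[P_a,Q_b].$$
Put $E_a=(N-1)P_a-[P_a,H]$ and $E'_b=(N-1)Q_b+[Q_b,H]$. Then
$$
\mu_bE_a=-\lambda_aE'_b=[(N-1)P_a,Q_b]-[P_a,(N-1)Q_b]-[[P_a,Q_b],H].
$$
By the Jacobi identity this equals $[E_a,Q_b]-[P_a,E'_b]$. Both $E_a$ and $E'_b$
vanish in degree one. In higher degrees their coefficients are combinations of
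nonempty words. So by induction on the degree $E_a=E'_b=0$.

Pair the coefficients of these two identities with a Lie polynomial $\ell$ of
degree $n-1$. It kills shuffle products, so
$$
(n-1)\langle P_a,\ell\rangle=(2n-3)[X_a,\langle G,\ell\rangle]
=-(n-1)\langle Q_a,\ell\rangle .
$$
Therefore
$\langle G,[a,\ell]\rangle=\langle P_a-Q_a,\ell\rangle
=\frac{2(2n-3)}{n-1}[X_a,\langle G,\ell\rangle]$.
By induction $\langle G,\ell\rangle=\binom{2n-2}{n-1}\ell(X)$ for all Lie
polynomials $\ell$ of degree $n$. Thus $g(z)-\binom{2n-2}{n-1}z$ is orthogonal
to all Lie polynomials. By Ree's theorem [R] it is a sum of shuffles. \qed

Lemmas \ref{one}--\ref{three} give
$$
R(u,Z(q))=(-1)^{\frac{n(n-1)}2}\frac{(2n-1)!}{(n-1)!^2}\Cor(x_0,\dots,x_n).
$$
Together with (\ref{tree}), Proposition \ref{gale} and (\ref{norm}), this shows
that $r_nt_n={\rm id}$. Theorem \ref{A} is proved.

\section{From pairs of simplices to configurations}

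{\bf 1. The groups $A_n(F)$}. Let $\dim W=n+1$. A pair $(L;M)$ of bases of $W$
is {\it admissible} if it has no common face. It is {\it generic} if any $n+1$
of its $2n+2$ vectors are independent. The group $A_n(F)$ of [G1, \S2] is
generated by admissible pairs, a degenerate simplex counting as zero. The
relations are projective invariance and, in each of $L$ and $M$, skew-symmetry,
additivity and dual additivity as in s.~2.1. All of them except projective
invariance hold for $[L]\otimes[M]\in\St^2(W)$.

The reduced coproduct of a generic pair is
\begin{equation}\label{nu}
\nu(L;M)=\sum_{I,J}\eps(\bar I,I)\,\eps(J,\bar J)\,
(l_I|l_0,l_{\bar I};m_0,m_J)\otimes(m_J|l_0,l_I;m_0,m_{\bar J}).
\end{equation}
Here $I,J$ are nonempty subsets of $\{1,\dots,n\}$ with $|I|+|J|=n$, and
$\bar I,\bar J$ are their complements. This sign agrees with the computation in
[G1, Proposition 2.3]. The sign in the definition preceding it differs by
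$(-1)^{|I||J|}$; with that choice one multiplies $a_n$ by $(-1)^{n(n-1)/2}$.

\medskip
{\bf 2. Proof of Theorem \ref{B}a)}. Write
$\sigma([L]\otimes[M])=\Alt_L\Alt_M[p_0|\dots|p_n]$, so that $p_k$ kills
$l_{k+1},\dots,l_n,m_0,\dots,m_{k-1}$. For $n\ge1$ put
$$
\alpha(L;M)=\Alt_L\Alt_M\Cor(\rho_0,\dots,\rho_n)\in\cG_n(F),\qquad
\rho_k=p_k(u)/p_k(v).
$$
By Theorem \ref{A}, $a_n=-t_n\alpha$ and $\bar a_n=-\alpha$. For $n=1$, too,
$-\alpha$ is the cross-ratio
$\Delta(l_0,m_0)\Delta(l_1,m_1)/\Delta(l_0,m_1)\Delta(l_1,m_0)$.

We shall repeatedly use the vector $u-\rho_kv$. It is killed by $p_k$, and
$\rho_i-\rho_k=p_i(u-\rho_kv)/p_i(v)$.

Let $M_j$ be the hyperplane spanned by $M\sm m_j$. Collect the orderings in
which $l_i$ and $m_j$ come last. They contribute only if $l_i\notin M_j$. Their
letter $p_n$ is the equation of $M_j$. The other letters form the symbol of
$y_{ij}=[L\sm l_i]\otimes[M\sm m_j]$ in the space $W/l_i\cong M_j$. Moving
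$\rho_n$ to the first place and translating it to $0$, we get
\begin{equation}\label{al}
\alpha(L;M)=\sum_{l_i\notin M_j}(-1)^{i+j}\phi(y_{ij};v_i,u_j).
\end{equation}
Here $v_i$ is the image of $v$ in $W/l_i$, and $u_j=u-\rho_nv\in M_j$.

No $m_j$ is proportional to $l_i$, so $\sum_j(-1)^jy_{ij}=0$ in $\St^2(W/l_i)$
by additivity. No $M_j$ is a face of $L$, so $\sum_i(-1)^iy_{ij}=0$ in
$\St^2(M_j)$ by (\ref{dual}). By (\ref{coc}), the right side of (\ref{al}) is
therefore the same for all nonzero $v_i\in W/l_i$ and $u_j\in M_j$. Thus
$\alpha$ does not depend on $u,v$, and so is projectively invariant. For fixed
$u,v$ it is a linear function of $[L]\otimes[M]$, so it respects the other
relations. \qed

{\bf Remark}. Taking $v_i=l_{i+1}$ and $u_j=m_{j+1}$ in (\ref{al}), with indices
modulo $n+1$, gives a formula for $a_n$ without auxiliary vectors.

\medskip
{\bf 3. Proof of Theorem \ref{B}b)}. Let $(L;M)$ and $u,v$ be generic. Then the
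$\rho_k$ are distinct, and formula (\ref{cob}) can be regrouped as
\begin{align*}
\delta\Cor(\rho_0,\dots,\rho_n)={}&\sum_{0<k<n}\Cor(\rho_k,\dots,\rho_n)\wedge
\Cor(\rho_0,\dots,\rho_k)\\
&+\sum_{b-a\ge2}\Cor(\rho_0,\dots,\rho_a,\rho_b,\dots,\rho_n)\wedge K_{ab},
\end{align*}
where $K_{ab}=\Cor(\rho_{a+1},\dots,\rho_b)-\Cor(\rho_a,\dots,\rho_{b-1})$.

{\it Step} 1. We show that the second sum vanishes after alternation. Its first
factor is unchanged by permutations of $P=(l_{a+1},\dots,l_b)$ and of
$Q=(m_a,\dots,m_{b-1})$. So it suffices to prove $\Alt_P\Alt_QK_{ab}=0$.

In $W'=W/\langle l_{b+1},\dots,l_n,m_0,\dots,m_{a-1}\rangle$ the tuples $P$ and
$Q$ span hyperplanes. These contain $u'=u-\rho_av$ and $u''=u-\rho_bv$
respectively. Collect the orderings in which $l$ is last in $P$ and $m$ is first
in $Q$. As in (\ref{al}), and using (\ref{coc}), they contribute
$$
\eps(P\sm l,l)\,\eps(m,Q\sm m)\,\phi([P\sm l]\otimes[Q\sm m];u',u''),
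$$
computed in $W'/\langle l,m\rangle$. Identify this space with
$U=\langle P\rangle\cap\langle Q\rangle$. The images of $P\sm l$ and $u'$ in $U$
do not depend on $m$. Those of $Q\sm m$ and $u''$ do not depend on $l$. Fix
$w\in U\sm0$ and write
$\phi(\,\cdot\,;u',u'')=\phi(\,\cdot\,;u',w)+\phi(\,\cdot\,;w,u'')$. By
(\ref{dual}), the first part vanishes on summing over $m$, and the second on
summing over $l$.

{\it Step} 2. Fix $k$ in the first sum. Now put $P=(l_0,\dots,l_k)$,
$A=(l_{k+1},\dots,l_n)$, $B=(m_0,\dots,m_{k-1})$ and $Q=(m_k,\dots,m_n)$. For
every ordering of $L$ and $M$ define
$$
\beta(P;B)=\Alt_P\Alt_B\Cor(\rho_0,\dots,\rho_k),\qquad
\gamma(A;Q)=\Alt_A\Alt_Q\Cor(\rho_k,\dots,\rho_n).
$$
The contribution of $k$ to $\delta\alpha$ is the following sum over splittings
of $L$ and $M$:
\begin{equation}\label{bg}
\sum\eps(P,A)\,\eps(B,Q)\,\gamma(A;Q)\wedge\beta(P;B).
\end{equation}
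As in (\ref{al}),
$$
\beta(P;B)=\sum_{l\in P}\eps(P\sm l,l)\,\phi([P\sm l]\otimes[B];v,u-\rho_kv).
$$
The term with $l$ is computed in $W/\langle A,l\rangle\cong\langle B\rangle$,
and the image of $u-\rho_kv$ in $\langle B\rangle$ does not depend on $l$. By
(\ref{dual}) and (\ref{coc}), we may replace this image by a nonzero vector
depending only on $B$. Each term then depends only on $P\sm l$ and $B$. So
$\beta$ is a simplicial coboundary as a function of $P$. In particular, with
$l_0$ now the fixed first vertex of $L$,
$$
\beta(P;B)=\sum_{l\in P}\eps(l,P\sm l)\,\beta(l_0,P\sm l;B).
$$
A tuple with a repeated vertex gives zero here. The same argument, applied to
the first member of $Q$, gives
$$
\gamma(A;Q)=\sum_{m\in Q}\eps(m,Q\sm m)\,\gamma(A;m_0,Q\sm m).
$$

{\it Step} 3. Substitute both identities in (\ref{bg}). Collect the terms with
$P\sm l=l_{\bar I}$ and $Q\sm m=m_{\bar J}$. Then $(l,A)$ runs over the
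splittings of $(l_0,l_I)$, and $(B,m)$ over those of $(m_0,m_J)$. By the
definition of $\alpha$,
\begin{align*}
\sum\eps(l,A)\,\gamma(A;m_0,m_{\bar J})&=\alpha(m_J|l_0,l_I;m_0,m_{\bar J}),\\
\sum\eps(B,m)\,\beta(l_0,l_{\bar I};B)&=\alpha(l_I|l_0,l_{\bar I};m_0,m_J).
\end{align*}
The signs are $\eps(l,l_{\bar I},A)=\eps(\bar I,I)\eps(l,A)$ and
$\eps(B,m,m_{\bar J})=\eps(J,\bar J)\eps(B,m)$. Comparing with (\ref{nu}), we
get $\delta\alpha=-(\alpha\wedge\alpha)\nu$. Since $\bar a=-\alpha$, this is the
assertion. \qed

{\bf 4. Proof of Theorem \ref{B}c)}. Let $\mathcal H_\bullet$ be the Lie
coalgebra of framed Hodge--Tate structures modulo products, and ${\rm per}$ its
canonical real period map [G4]. We use the following known facts.

(H1) Correlators define a morphism of Lie coalgebras
${\rm Hod}:\cG_\bullet(\C)\to\mathcal H_\bullet$ [KRS1]. The period of
${\rm Hod}\Cor(x_0,\dots,x_n)$ is the Hodge correlator [G4]. Up to a nonzero
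constant, this is the sum over plane trivalent trees of
$\int_{\C^{n-1}}g_1\,d^{\C}g_2\wedge\dots\wedge d^{\C}g_{2n-1}$, taken with the
canonical orientation of the tree. Here $d^{\C}=\partial-\bar\partial$, and $g_i$
is the logarithm of the distance between the ends of the $i$-th edge; see
[M, \S1.2].

(H2) Hodge correlators are continuous away from $x_0=\dots=x_n$ [M].

(H3) For generic pairs, the classes $h(L;M)\in\mathcal H_n$ of
$H^n(\C\PP^n\sm L,M)$ form a variation and are skew-symmetric. With suitable
signs of the framings, $h$ is the cross-ratio for $n=1$, and
$\delta h=(h\wedge h)\nu$ ([BGSV]; see also [G3, \S2.1]).

(H4) Rigidity: on a smooth connected variety, a linear combination of variations
of $n$-framed Hodge--Tate structures, $n\geq2$, is constant in $\mathcal H_n$ if
its cobracket vanishes everywhere. This is a standard consequence of Griffiths
transversality; see [GR], [M].

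\medskip
Replacing $d^\C$ by $d$ in (H1) multiplies the top-degree form by $(-1)^{n-1}$.
The integral for $T$ then becomes the integral (\ref{LG}) for $X_T(x)$. Both our
ordering of the edges and the canonical orientation make the two trees of a flip
cancel on their common contraction. So they agree up to a sign depending only on
$n$. Hence, for some $c_n\ne0$,
\begin{equation}\label{per}
{\rm per}\,{\rm Hod}\Cor(x_0,\dots,x_n)=c_n\,\cL^G_n(t_n(x_0,\dots,x_n)).
\end{equation}

Next we show by induction that $h={\rm Hod}\,\bar a_n$ on generic pairs. This
holds for $n=1$. For $n\geq2$, the difference has zero cobracket by b), (H1),
(H3) and the induction hypothesis. On the Zariski open set where a given choice
of $u,v$ is generic, it is a combination of variations. These sets cover the
irreducible space of generic pairs, so the difference is constant by (H4). It
changes sign when $l_0$ and $l_1$ are exchanged, so it is zero. With (\ref{per})
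this proves the formula for generic pairs.

Finally let a sequence of generic pairs tend to an admissible pair $(L;M)$. It
suffices to prove that $\cL_n$ tends to $c_n\cL_n^G(a_n(L;M))$ along a
subsequence. So we may assume that all letters of the symbols converge. Choose
$u,v$ generic for all the pairs, so that $p(u)/p(v)$ is also finite and
injective on the limit letters.

In each limit word, the first and last letters are equations of a face of $L$
and of a face of $M$. They are distinct by admissibility. Thus (H2) allows us to
pass to the limit in every term of ${\rm per}\,{\rm Hod}\,\alpha$. Since $L$ and
$M$ have no common face, Lemma \ref{lim} shows that the limit of the symbols is
$\sigma([L]\otimes[M])$. So $\cL_n$ tends to
$-{\rm per}\,{\rm Hod}\,\alpha(L;M)$, which equals $c_n\cL_n^G(a_n(L;M))$ by
(\ref{per}). Theorem \ref{B} is proved.

\bigskip\noindent
{\bf REFERENCES}
\begin{itemize}
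\item[{[A]}] Aomoto K.: {\it Addition theorem of Abel type for hyperlogarithms},
Nagoya Math. J. 88 (1982), 55--71.
\item[{[BGSV]}] Beilinson A.A., Goncharov A.B., Schechtman V.V., Varchenko A.N.:
{\it Aomoto dilogarithms, mixed Hodge structures and motivic cohomology of pairs
of triangles on the plane}, The Grothendieck Festschrift I, 1990, 135--172;
{\it Projective geometry and algebraic K-theory}, Leningrad Math. J. 2 (1991),
523--576.
\item[{[CGR]}] Charlton S., Gangl H., Radchenko D.: {\it Explicit formulas for
Grassmannian polylogarithms}, arXiv:1909.13869.
\item[{[CRR]}] Charlton S., Radchenko D., Rudenko D.: {\it Multiple
polylogarithms and the Steinberg module}, arXiv:2505.02202.
\item[{[G1]}] Goncharov A.B.: {\it Geometry of the trilogarithm and the motivic
Lie algebra of a field}, arXiv:math/0011168.
\item[{[G2]}] Goncharov A.B.: {\it Periods and mixed motives},
arXiv:math/0202154.
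\item[{[G3]}] Goncharov A.B.: {\it A simple construction of Grassmannian
polylogarithms}, Adv. Math. 241 (2013), 79--102.
\item[{[G4]}] Goncharov A.B.: {\it Hodge correlators}, J. reine angew. Math. 748
(2019), 1--138.
\item[{[GR]}] Goncharov A.B., Rudenko D.: {\it Motivic correlators, cluster
varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\item[{[GZ]}] Goncharov A.B., Zhao J.: {\it Grassmannian trilogarithms},
Compositio Math. 127 (2001), 83--108.
\item[{[K]}] Kontsevich M.: {\it Deformation quantization of Poisson manifolds},
Lett. Math. Phys. 66 (2003), 157--216.
\item[{[KRS1]}] Kupers A., Rudenko D., Sierra I.: {\it The Goncharov Lie
coalgebra of a field}, arXiv:2606.23863.
\item[{[KRS2]}] Kupers A., Rudenko D., Sierra I.: {\it Mixed Tate motives over
number fields}, arXiv:2608.26392.
\item[{[M]}] Malkin N.: {\it Shuffle relations for Hodge and motivic
correlators}, arXiv:2003.06521.
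\item[{[OS]}] Orlik P., Solomon L.: {\it Combinatorics and topology of
complements of hyperplanes}, Invent. Math. 56 (1980), 167--189.
\item[{[PW]}] Patzt P., Willwacher T.: {\it The graph complex and the homology
of the general linear groups revisited}, arXiv:2610.12263.
\item[{[R]}] Reutenauer C.: {\it Free Lie algebras}, Oxford University Press,
1993.
\item[{[Z]}] Zhao J.: {\it Motivic complexes of weight three and pairs of
simplices in projective 3-space}, Adv. Math. 161 (2001), 141--208.
\end{itemize}
\end{document}
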